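\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{claim}{Claim}
\newenvironment{pfclaim}{\begin{trivlist}\item[]\textsc{Proof of Claim.}}%
  {\hfill$\blacktriangleleft$\end{trivlist}}

\newcommand{\MSO}{\mathrm{MSO}}
\newcommand{\WMSO}{\mathrm{WMSO}}
\newcommand{\muML}{\mu\mathrm{ML}}
\newcommand{\mucML}{\mu_c\mathrm{ML}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\bis}{\mathrel{\underline{\leftrightarrow}}}
\newcommand{\bPi}[1]{\mathbf{\Pi}^0_{#1}}
\newcommand{\ext}[1]{\llbracket #1\rrbracket}
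\newcommand{\gap}{\mathrm{gap}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Tok}{\widehat{A}}

\title{Weak MSO: Separation and the Borel Fragment of MSO}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a formula of the modal $\mu$-calculus defines a Borel class of countable trees exactly when it is equivalent to a formula of the continuous fragment $\mucML$, and that an MSO-definable class of trees is Borel exactly when it is definable in weak MSO. Both statements were conjectured by Carreiro, Facchini, Venema and Zanasi, and the first strengthens their theorem that $\mucML$ is the bisimulation-invariant fragment of weak MSO. More generally, every Borel set separating two such properties can be replaced by a weakly definable one. On the binary tree the replacement preserves the level: two regular languages separated by a $\bPi{k}$ set are separated by a weak alternating automaton of index $(0,k)$. This settles conjectures of Skurczy\'nski and of Duparc and Murlak. The proof combines a Borel game, played on sequences of automaton states, with Kruskal's theorem.
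\end{abstract}

\section{Introduction}

\paragraph{Expressiveness and topology.}
This paper asks which properties expressible in monadic second-order logic ($\MSO$) can already be expressed in its weak variant ($\WMSO$), where set quantifiers range over finite sets. Modulo bisimilarity, both logics have modal counterparts. Janin \& Walukiewicz~\cite{JW} identified the counterpart of $\MSO$ as the modal $\mu$-calculus $\muML$. Carreiro, Facchini, Venema \& Zanasi~\cite{CFVZ14,CFVZ20} proved that
\begin{equation}\label{eq:old}
\mucML\equiv\WMSO/{\bis}\quad\text{(over all labelled transition systems)},
\end{equation}
where $\mucML$ is the fragment of $\muML$ in which least fixpoints are taken only of continuous formulas.

There is a topological obstruction to weak definability. A countable tree has countably many finite subsets, so every $\WMSO$-definable class of countable trees is \emph{Borel}. Well-foundedness is not Borel, and hence $\mu p.\Box p$ has no equivalent in $\WMSO$. The paper~\cite{CFVZ14} ends with the conjecture that there is no other obstruction: $\WMSO$ should capture the Borel part of $\MSO$, and $\mucML$ the Borel part of $\muML$.

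\paragraph{The Borel fragment.}
We prove both halves of this conjecture, in the stronger form of separation theorems. A set $S$ \emph{separates} $K$ from $K'$ if $K\subseteq S$ and $S\cap K'=\emptyset$. Two sentences are \emph{Borel separable} if some Borel set separates the countable tree models of the first from those of the second. This set may have any countable rank, and it need not be invariant under bisimilarity or even under isomorphism.

\begin{theorem}\label{t:modal}
Let $\varphi$ and $\psi$ be bisimulation-invariant sentences, each belonging to $\MSO$ or to $\WMSO$. Then $\varphi$ and $\psi$ are Borel separable iff there is a formula $\chi\in\mucML$ such that $\varphi\models\chi$ and $\psi\models\neg\chi$ over all labelled transition systems.
\end{theorem}

Take $\psi=\neg\varphi$. For $\varphi\in\WMSO$ the topological hypothesis always holds, and we recover the difficult inclusion in \eqref{eq:old}, which our proof does not use. For $\varphi\in\muML$ we obtain
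\begin{equation}\label{eq:new}
\mucML\equiv\muML\cap\mathrm{Borel}.
\end{equation}
In particular, a $\mu$-calculus formula that has an equivalent in the infinitary logic $L_{\omega_1\omega}$ already has one in $\mucML$. Without bisimulation invariance we have the following.

\begin{theorem}\label{t:trees}
Two $\MSO$-sentences $\varphi$ and $\psi$ are Borel separable iff there is a sentence $\chi\in\WMSO$ such that $\varphi\models\chi$ and $\psi\models\neg\chi$ over all trees, of arbitrary branching degree.
\end{theorem}

\paragraph{Binary trees.}
For regular languages of infinite binary trees, the conjecture that Borel implies weakly definable goes back to Skurczy\'nski~\cite{Sku}, who found weakly definable languages at every finite Borel level. Duparc \& Murlak~\cite{DuMu} showed that weak alternating automata of index $(0,k)$ recognize only $\bPi{k}$ sets. They conjectured that the weak index and Borel hierarchies coincide on weakly definable languages; see also~\cite{Mur}.

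These conjectures have been confirmed for restricted automata and for low levels. Niwi\'nski \& Walukiewicz~\cite{NW} and Murlak~\cite{Mur} dealt with deterministic automata, and Facchini, Murlak \& Skrzypczak~\cite{FMS} with game automata. The two results closest to ours allow nondeterminism. Skrzypczak \& Walukiewicz~\cite{SW} proved that a Borel language recognized by a B\"uchi automaton is weakly definable. Cavallari, Michalewski \& Skrzypczak~\cite{CMS} proved that every regular $\bPi{2}$ language has weak index $(0,2)$. We refer to~\cite{BCPS} for the classes below that level. Our third theorem covers all automata and all levels.

\begin{theorem}\label{t:binary}
Let $K$ and $K'$ be regular languages of infinite binary trees.
\begin{enumerate}[(1)]
\item For $1\le k<\omega$, some $\bPi{k}$ set separates $K$ from $K'$ iff the language of some weak alternating automaton of index $(0,k)$ does.
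\item Some Borel set separates $K$ from $K'$ iff some $\WMSO$-definable language does.
\end{enumerate}
In particular, every Borel regular language is $\WMSO$-definable and has finite Borel rank.
\end{theorem}

The special cases just mentioned come with decision procedures. Our proof does not yield an algorithm for deciding whether a regular language is Borel.

\paragraph{Proof of main result.}
We introduce a game in which player $\exists$ builds a branch of a tree together with several runs on it. A position is a \emph{chain}: a list of automaton states with an ordinal between any two neighbours. Informally, the ordinal is the Borel level up to which the run on its left can imitate the run on its right. Her opponent $\forall$ chooses the directions, and may duplicate part of the chain at the cost of a smaller ordinal. At most one run reaches the right end infinitely often, and $\exists$ has to make that run accepting.

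The argument has three steps. First, a Baire category argument shows that a Borel separator prevents $\exists$ from winning, so that $\forall$ wins by Borel determinacy. Second, we annotate his positions with ordinal progress measures. The annotated chains are well-quasi-ordered, so by forgetting runs he can stay within finitely many of them. Third, such a bounded strategy yields a separator built from finitely many nested safety conditions.

Several ingredients are borrowed. Games in which one player restarts the runs of the other appear in~\cite{SW,CMS}. The category argument follows the pattern of Steel's retagging lemma~\cite{Steel} and of the back-and-forth relations in~\cite{AK}, and the moves on chains resemble Coquand's interaction sequences~\cite{Coq}. The progress measures are a variant of the signatures of~\cite{SE}. The order on chains is a gap embedding as in~\cite{Gor}, and the passage to a finite basis is familiar from well-structured transition systems~\cite{FS}.

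\paragraph{Overview of paper.}
Section~\ref{sec:prel} collects notation and the results that we quote. Section~\ref{sec:chains} develops the combinatorics of chains. Section~\ref{sec:game} defines the game and carries out the first two steps, and Section~\ref{sec:sep} carries out the third. The three theorems are derived in Section~\ref{sec:char}.

\section{Preliminaries}\label{sec:prel}

\subsection{Transition systems and trees}

Fix a finite set $\mathsf P$ of proposition letters, and call $C=\wp(\mathsf P)$ the set of \emph{colours}. A \emph{labelled transition system} (LTS) is a directed graph with a distinguished node and a colouring of its nodes. It is a \emph{tree} if every node is reached from the distinguished node by exactly one path. Trees may have leaves and any branching degree. The subtree of $x$ at a node $u$ is $x.u$. The \emph{$\omega$-unravelling} $x^\omega$ of a tree $x$ is obtained by recursively replacing every child by $\omega$ copies. It is bisimilar to $x$ through the projection $\pi\colon x^\omega\to x$.

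A \emph{binary tree} over a finite alphabet $\Sigma$ is a map $t\colon\{0,1\}^*\to\Sigma$. These maps form a Polish space $T_\Sigma$ under the product topology. The coloured nonempty prefix-closed subsets of $\omega^*$ form a Polish space $\cT$ in the same way, and $\cT$ contains a copy of every countable tree. Borel separability of sentences refers to their models in $\cT$.

For $\Sigma=C\times\{0,1\}$ we call the components of a letter its \emph{colour} and its \emph{flag}, and we let $t\in T_\Sigma$ code a tree $D(t)\in\cT$. For $s=n_1\cdots n_j\in\omega^*$ put $\bar s=1^{n_1}0\cdots1^{n_j}0$. A node $s$ of $D(t)$ has the colour of $t(\bar s)$, and it has the child $sn$ iff the flags at $\bar s,\bar s1,\dots,\bar s1^n$ are all $1$. The map $D$ is continuous, and every countable tree is isomorphic to some $D(t)$.

\subsection{Logics}

We use the standard syntax and semantics of $\MSO$, $\WMSO$ and $\muML$, and regard $\muML$ as a fragment of $\MSO$. The formulas $\varphi$ of $\mucML$, and the formulas $\theta\in\Con_{\mathsf Q}$ that are \emph{continuous} in a set $\mathsf Q$ of variables, are generated simultaneously by
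\[
\varphi::=p\mid\neg\varphi\mid\varphi\vee\varphi\mid\Diamond\varphi\mid\mu p.\theta',
\qquad
\theta::=q\mid\varphi'\mid\theta\vee\theta\mid\theta\wedge\theta\mid\Diamond\theta\mid\mu p.\theta''.
\]
Here $q\in\mathsf Q$, $\theta'\in\Con_{\{p\}}$, $\theta''\in\Con_{\mathsf Q\cup\{p\}}$, and $\varphi'$ is a formula of $\mucML$ with no free variable in $\mathsf Q$.

\begin{fact}[\cite{CFVZ14,CFVZ20}]\label{f:easy}
Every formula of $\mucML$ is equivalent, over all LTSs, to a $\WMSO$-sentence.
\end{fact}

A quantifier over finite sets is a countable disjunction of blocks of first-order quantifiers. Hence $\WMSO$ translates into $L_{\omega_1\omega}$. It follows that $\WMSO$ defines only Borel subsets of $\cT$ and $T_\Sigma$, and that each satisfiable $\WMSO$-sentence has a countable model.

\subsection{Parity automata}

An infinite sequence of integers with finite range is \emph{accepting} if the largest value occurring infinitely often is even. A \emph{table} is a set $I$ with a set of \emph{transitions} $(i,c,i_0,i_1)\in I\times\Sigma\times I\times I$. The power $I^n$ is a table in which all coordinates take a transition on the same letter.

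A \emph{binary automaton} $\bbA=(A,\Delta,\Omega)$ is a finite table with a priority map $\Omega\colon A\to\mathbb N$. A run on $t$ is a map $\rho\colon\{0,1\}^*\to A$ with $(\rho(s),t(s),\rho(s0),\rho(s1))\in\Delta$ for all $s$. It is accepting if its priorities along every branch are. We write $L(a)$ for the set of trees having an accepting run with $a$ at the root. These sets are the \emph{regular} languages.

A \emph{weak alternating automaton of index $(i,k)$} is an alternating parity automaton on binary trees whose priorities lie in $\{i,\dots,k\}$ and never decrease along a transition. As in~\cite{Mur}, we allow $\varepsilon$-moves.

\begin{fact}\label{f:binary}
A subset of $T_\Sigma$ is regular iff it is $\MSO$-definable~\cite{Rab}. It is recognized by a weak alternating automaton iff it is $\WMSO$-definable~\cite{MSS}. If that automaton has index $(0,k)$ with $k\ge1$, then the set is $\bPi{k}$~\cite{DuMu,Mur}.
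\end{fact}

A \emph{branching automaton} $\bbB=(B,\delta,\Omega)$ has a finite set $B$ of states and a priority map $\Omega$. Each $\delta(b,c)$, for $b\in B$ and $c\in C$, is a finite set of pairs $(M,Q)$, where $M$ is a finite multiset over $B$ and $Q\subseteq B$. A run on a tree assigns to every node $s$, of colour $c$, a state $\rho(s)$, a pair $(M_s,Q_s)\in\delta(\rho(s),c)$, and a finite set of \emph{named} children. The states of the named children must form the multiset $M_s$, and all other children must have states in $Q_s$. The run is accepting if its priorities along every infinite branch are. These are the nondeterministic $\MSO$-automata of Walukiewicz.

\begin{fact}[\cite{Wal,JW}]\label{f:wal}
For each $\MSO$-sentence $\varphi$ there is a branching automaton with a state $b$ such that a tree satisfies $\varphi$ iff it has an accepting run with $b$ at the root.
\end{fact}

\subsection{Borel sets and well-quasi-orders}

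The $\bPi{1}$ sets are the closed sets. For $1<\xi<\omega_1$, a set is $\bPi{\xi}$ if its complement is a countable union of sets, each of which is $\bPi{\eta}$ for some $1\le\eta<\xi$.

\begin{fact}[see~\cite{Kec}]\label{f:dst}
\begin{enumerate}[(1)]
\item In a Polish space no nonempty open set is meagre, and every nonmeagre Borel set is comeagre in some nonempty open set.
\item (Lusin--Souslin) If a continuous map between Polish spaces is injective on a Borel set, then the image of that set is Borel.
\item (Martin) Every two-player game of perfect information with countably many moves and a Borel winning condition is determined.
\end{enumerate}
\end{fact}

A quasi-order is a \emph{well-quasi-order} (wqo) if each subset $W$ has a finite subset $W_0$ such that every element of $W$ lies above an element of $W_0$. Finite sets ordered by equality are wqos. So are well-orders, and finite products of wqos. We need the following case of Kruskal's theorem.

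\begin{fact}[\cite{Hig,Kru}]\label{f:kruskal}
Consider the finite terms built from a wqo of constants and a wqo of binary operation symbols. They are well-quasi-ordered by the least relation $\trianglelefteq$ that extends the order on constants and satisfies:
\begin{itemize}
\item $s\trianglelefteq g(t_0,t_1)$ if $s\trianglelefteq t_0$ or $s\trianglelefteq t_1$;
\item $f(s_0,s_1)\trianglelefteq g(t_0,t_1)$ if $f\le g$, $s_0\trianglelefteq t_0$ and $s_1\trianglelefteq t_1$.
\end{itemize}
\end{fact}

\section{Chains, switches and threads}\label{sec:chains}

This section introduces the positions and moves of our game, without reference to automata. We show that positions are well-quasi-ordered, and then study infinite sequences of moves.

\subsection{Chains and embeddings}

\begin{definition}
A \emph{chain} over a set $\Lambda$ is a word
\[
w=\lambda_0\,\xi_1\,\lambda_1\cdots\xi_n\,\lambda_n\qquad(n\ge0)
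\]
with \emph{labels} $\lambda_i\in\Lambda$ and \emph{gaps} $1\le\xi_i<\omega_1$. Its \emph{places} are $0,\dots,n$, its \emph{last} place is $n$, and its \emph{shape} is $(\xi_1,\dots,\xi_n)$. For $i\le j$, we write $w[i,j]$ for the factor from $\lambda_i$ to $\lambda_j$, and put $\gap_w(i,j)=\min\{\xi_{i+1},\dots,\xi_j\}$, with $\gap_w(i,i)=\infty$.

Let $\Lambda$ be quasi-ordered. An \emph{embedding} of $v$ into $w$ is a strictly increasing map $e$ from the places of $v$ to those of $w$ such that the label of $i$ is at most that of $e(i)$, and
\[
\gap_v(i,i+1)\le\gap_w(e(i),e(i+1))
\]
whenever $i$ is not last. It is \emph{pointed} if it maps the last place to the last place.
\end{definition}

\begin{proposition}\label{p:wqo}
If $\Lambda$ is a wqo, then the chains over $\Lambda$ are well-quasi-ordered by pointed embeddability.
\end{proposition}

\begin{proof}
Regard labels as constants and ordinals as binary operation symbols. A chain with one place is a constant. Write any other chain as $u\,\xi\,v$, where $\xi$ is the leftmost occurrence of its least gap, and let its term be $\xi$ applied to the terms of $u$ and $v$. If the terms of two chains are related by $\trianglelefteq$, then the first chain embeds into the second. This follows by induction on $\trianglelefteq$. For the last clause, join the two embeddings: the gap at the junction is $f$, and all gaps of the target are at least $g\ge f$. So Fact~\ref{f:kruskal} applies. To obtain pointed embeddings, first add to each label a bit, ordered by equality, that marks the last place.
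\end{proof}

\subsection{Switches}

\begin{definition}\label{d:switch}
Let $w$ be a chain with last place $n$. A \emph{switch} on $w$ is a pair $(\eta,j)$, where $\eta<\omega_1$ and $j$ is a place with $\gap_w(j,n)>\eta$. Let $l\le j$ be least with $\gap_w(l,j)>\eta$. The \emph{result} of the switch is
\[
w^+=\begin{cases}
w\;\eta\;w[l,j]&\text{if }\eta>0,\\
w[l,j]&\text{if }\eta=0\quad(\text{in which case }l=0).
\end{cases}
\]
The places of the final factor $w[l,j]$ are \emph{copies}, and any other places of $w^+$ are \emph{originals}. Each place of $w^+$ is a \emph{child} of the place of $w$ that it comes from.
\end{definition}

Note that $w[l,n]$ is the longest suffix of $w$ whose gaps all exceed $\eta$.

\begin{lemma}\label{l:gaps}
Let $i<i'$ be places of $w$, and let $g=\gap_w(i,i')$.
\begin{enumerate}[(1)]
\item The gap in $w^+$ between a child of $i$ and a child of $i'$ is at most $g$. It is less than $g$ if the child of $i'$ comes first.
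\item For every child of $i'$ there is a child of $i$ to its left, at gap exactly $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two originals keep their order and their gap, and so do two copies. The original of $i$ precedes the copy of $i'$, at gap $\min(g,\eta)$. If $i$ has a copy then $g>\eta$, and the original of $i'$ precedes that copy at gap $\eta$. This proves (1).

For (2), match an original with an original. Match the copy of $i'$ with the copy of $i$ if $i\ge l$. If $i<l\le i'$, then $1\le g\le\eta$, and the original of $i$ will do.
\end{proof}

\subsection{Threads}

\begin{definition}
An \emph{evolution} consists of chains $w_0,w_1,\dots$, a switch on each $w_n$, and pointed embeddings $e_n$ of $w_{n+1}$ into $w_n^+$. Labels are ignored in this definition. The evolution is \emph{exact} if each $w_{n+1}$ has the shape of $w_n^+$, so that $e_n$ is the identity.

A \emph{thread} is a sequence $(i_n)_{n<\omega}$ such that $i_n$ is a place of $w_n$ and $e_n(i_{n+1})$ is a child of $i_n$. It is \emph{dominant} if $i_n$ is last for infinitely many $n$.
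\end{definition}

Observe that $i_{n+1}$ determines $i_n$.

\begin{proposition}\label{p:unique}
An exact evolution has at most one dominant thread.
\end{proposition}

\begin{proof}
Two distinct threads occupy distinct places from some time on. By Lemma~\ref{l:gaps}(1), the ordinal gap between them then never increases, and it decreases whenever their order is reversed. So one of them eventually stays to the left of the other, and is never last again.
\end{proof}

\begin{proposition}\label{p:exists}
An evolution whose chains and switches use only finitely many ordinals has a dominant thread.
\end{proposition}

\begin{proof}
We may assume that the ordinals lie in $\{0,\dots,k\}$. We use a nested multiset ordering~\cite{DeMa}. Let $v$ be a chain whose labels are ordinals and whose gaps lie in $\{\xi,\dots,k\}$. We define an ordinal $\|v\|_\xi$ by downward induction on $\xi\le k+1$. If $\xi=k+1$, then $v$ has one place and $\|v\|_\xi$ is its label. Otherwise, cut $v$ at all gaps equal to $\xi$ into \emph{blocks} $v_1,\dots,v_m$, and put
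\[
\|v\|_\xi=\omega^{\|v_1\|_{\xi+1}}\oplus\dots\oplus\omega^{\|v_m\|_{\xi+1}}.
\]
Here $\oplus$ is the natural sum. It is strictly monotone, and the ordinals below any power of $\omega$ are closed under it.

\begin{claim}
If $v$ embeds into $v'$ and $v\ne v'$, then $\|v\|_\xi<\|v'\|_\xi$ whenever both are defined.
\end{claim}

\begin{pfclaim}
The case $\xi=k+1$ is clear. For $\xi\le k$, each block of $v$ is mapped into a single block of $v'$. Compare the summand of a block $u$ of $v'$ with the total contribution of the blocks mapped into $u$. If there is exactly one such block, then by induction it contributes less, unless it equals $u$. Otherwise all such blocks are shorter than $u$. By induction each contributes less than $\omega^{\|u\|_{\xi+1}}$, and hence so do all of them together. Thus $\|v\|_\xi<\|v'\|_\xi$ unless the two chains have the same sequence of blocks.
\end{pfclaim}

Let $v^*$ be $v$ with its last label increased by one. For every switch $(\eta,j)$ on $v$ with $\eta\le k$ we have
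\begin{equation}\label{eq:drop}
\|v^+\|_1<\|v^*\|_1.
\end{equation}
For $\eta=0$ this follows from the Claim. For $\eta>0$, let $z$ and $u$ be the longest suffixes of $v$ with all gaps $\ge\eta$ and $>\eta$, respectively. Passing from $z^*$ to $z\,\eta\,v[l,j]$ replaces the block $u^*$ by the two blocks $u$ and $v[l,j]$. Both have smaller norm by the Claim, so $\|z\,\eta\,v[l,j]\|_\eta<\|z^*\|_\eta$. At each level below $\eta$ only the last block changes, so the inequality propagates to~\eqref{eq:drop}.

Now suppose that there is no dominant thread. Call a place $i'$ of $w_{n+1}$ a successor of the place $i$ of $w_n$ if $e_n(i')$ is a child of $i$. The relation ``is a last place reachable by one or more successor steps from'' is then well-founded. Let $v_n$ be $w_n$ with each place labelled by its rank in this relation. The rank does not increase along a successor step, and it decreases if the step ends in a last place. Hence $e_n$ embeds $v_{n+1}^*$ into $v_n^+$. This gives
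\[
\|v_{n+1}^*\|_1\le\|v_n^+\|_1<\|v_n^*\|_1
\]
for all $n$, which is impossible.
\end{proof}

\section{A game for Borel separation}\label{sec:game}

In this section and the next we fix a binary automaton $\bbA=(A,\Delta,\Omega)$ and states $a,b\in A$.

A \emph{token} is a pair $(q,m)$ with $q\in A$ and $m\in\Omega[A]\cup\{-1\}$. Its \emph{weight} is $\max(m,\Omega(q))$. The number $m$ will record the largest priority seen since the token was most recently in last place. The tokens form a finite table $\Tok$, with transitions
\[
\big((q,m),c,(q_0,m'),(q_1,m')\big),\qquad\text{where }(q,c,q_0,q_1)\in\Delta\text{ and }m'=\max(m,\Omega(q)).
\]

\begin{definition}
Let $1\le\alpha<\omega_1$. The game $\cG_\alpha$ is played on chains over $\Tok$, starting from $(b,-1)\,\alpha\,(a,-1)$. A round from the chain $w$ has three steps.
\begin{enumerate}
\item $\forall$ picks a switch $(\eta,j)$ on $w$ with $\eta\le\alpha$.
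\item $\exists$ picks a letter $c$ and, for each place of $w^+$, a transition on $c$ from its label. She loses if she cannot do so.
\item $\forall$ picks a direction $d\in\{0,1\}$. Each label of $w^+$ is replaced by the $d$-successor in its transition. Then the second component of the last label is reset to $-1$.
\end{enumerate}
The \emph{lossy} game has a fourth step, in which $\forall$ replaces the chain by one with a pointed embedding into it. He specifies the embedding, and tokens are ordered by equality.

An infinite match of either game is an evolution, and a match of $\cG_\alpha$ is an exact one. The \emph{score} of a thread $(i_n)$ in round $n$ is the weight of the label of $i_n$ if $i_{n+1}$ is last, and $-1$ otherwise. A thread is \emph{good} if its sequence of scores is accepting. Player $\exists$ wins an infinite match iff it has a good thread.
\end{definition}

The nonnegative scores of a dominant thread are the maxima of $\Omega$ over consecutive segments of its sequence of states. So a thread is good iff it is dominant and the priorities of its states form an accepting sequence.

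\begin{example}
Let $L(b)$ be the $\bPi{2}$ set of trees with infinitely many letters $c$ on the leftmost branch, and let $L(a)$ be its complement, both recognized deterministically. Write $\mathsf b$ and $\mathsf a$ for the tokens descending from $b$ and $a$. In $\cG_2$, player $\forall$ always picks direction $0$. He first switches from $\mathsf b\,2\,\mathsf a$ to $\mathsf b\,2\,\mathsf a\,1\,\mathsf b$, and then keeps copying the last place with $\eta=1$. When $\exists$ plays $c$, he returns to $\mathsf b\,2\,\mathsf a$ by the switch $(0,1)$ and starts again. The dominant thread descends from $a$ if $c$ occurs infinitely often, and from $b$ otherwise. In neither case is it good.
\end{example}

The main result of this section is the following.

\begin{theorem}\label{t:bounded}
Suppose that a $\bPi{\alpha}$ set separates $L(b)$ from $L(a)$. Then there are integers $k,N\ge1$ with $k\le\alpha$ such that $\forall$ has a winning strategy in the lossy version of $\cG_k$ under which every round starts from a chain with at most $N$ places.
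\end{theorem}

It follows from Propositions~\ref{p:det}, \ref{p:category} and~\ref{p:basis} below. A \emph{history} is a finite sequence of complete rounds, and $w_h$ is the chain reached after the history $h$.

\subsection{Determinacy and Baire category}

\begin{proposition}\label{p:det}
The game $\cG_\alpha$ is determined.
\end{proposition}

\begin{proof}
There are countably many moves, so the infinite matches form a Polish space. The pairs consisting of such a match and one of its good threads form a Borel subset of the product of this space with $\omega^\omega$. By Proposition~\ref{p:unique}, the first projection is injective on this subset. Hence the winning condition is Borel by Fact~\ref{f:dst}(2), and Fact~\ref{f:dst}(3) applies.
\end{proof}

\begin{proposition}\label{p:category}
If $\exists$ has a winning strategy in $\cG_\alpha$, then no $\bPi{\alpha}$ set separates $L(b)$ from $L(a)$.
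\end{proposition}

\begin{proof}
Let $f$ be such a strategy. A \emph{development} assigns to each $s\in\{0,1\}^*$ an $f$-guided history $h_s$ and a place $i_s$ of $w_{h_s}$, such that
\begin{itemize}
\item $h_\varepsilon$ is empty;
\item $h_{s0}$ and $h_{s1}$ extend $h_s$ by one round, with the same switch and with directions $0$ and $1$;
\item $i_{s0}=i_{s1}$ is a child of $i_s$.
\end{itemize}
The letter that $f$ chooses in this round is the label at $s$ of a binary tree, the \emph{output} of the development. Developments form a closed subset of a countable product of countable discrete spaces, hence a Polish space. The output map is continuous.

A \emph{condition} of depth $n$ is an assignment as above, defined for $|s|\le n$. Any condition extends to one of depth $n+1$ in which all the new places are last: at each $s$ of length $n$, use the switch $(0,i_s)$. So the set $[p]$ of developments extending a condition $p$ is nonempty, and these sets form a basis of clopen sets. Write $p\Vdash S$ if the output lies in $S$ for comeagrely many developments in $[p]$.

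The same extension shows that comeagrely many developments have infinitely many depths at which every $i_s$ is last. Along any branch of such a development, the $h_s$ form an $f$-guided match and the $i_s$ form a dominant thread. This thread is good, because $f$ is winning and there is no other dominant thread. So the states at the places $i_s$ form an accepting run on the output. If $p_b$ and $p_a$ are the conditions of depth $0$ with $i_\varepsilon=0$ and $i_\varepsilon=1$, we therefore have
\begin{equation}\label{eq:forces}
p_b\Vdash L(b)\qquad\text{and}\qquad p_a\Vdash L(a).
\end{equation}

For $1\le\xi\le\alpha$, write $p\preceq_\xi p'$ if $p$ and $p'$ have the same depth $n$ and the same histories, and for each $s$ of length $n$ their places satisfy $i_s<i'_s$ and $\gap(i_s,i'_s)\ge\xi$. This relation has two properties.
\begin{enumerate}[(i)]
\item \emph{If $p\preceq_\xi p'$ and $q'$ extends $p'$, then $q\preceq_\xi q'$ for some $q$ extending $p$.} Apply Lemma~\ref{l:gaps}(2) at each new node.
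\item \emph{If $p\preceq_\xi p'$ and $1\le\eta<\xi$, then $q'\preceq_\eta q$ for some $q$ extending $p$ and $q'$ extending $p'$.} Let $i<i'$ be the two places at a node of maximal depth. First play a round with the switch $(0,i')$. This keeps both places and their gap, and makes $i'$ last. At both successor nodes play the switch $(\eta,i)$, which is legal since $\eta<\xi$. Let $q$ take the copy of $i$, and let $q'$ take the original of $i'$. The latter precedes the former at gap $\eta$.
\end{enumerate}

\begin{claim}
If $S$ is $\bPi{\xi}$, $p\preceq_\xi p'$ and $p\Vdash S$, then $p'\Vdash S$.
\end{claim}

\begin{pfclaim}
We use induction on $\xi$. Suppose that $p'\not\Vdash S$.

If $\xi=1$, then $S$ is closed. So some extension $q'$ of $p'$ fixes a finite part of the output that no tree in $S$ has. The condition $q$ given by (i) fixes the same part, contradicting $p\Vdash S$.

If $\xi>1$, write the complement of $S$ as a countable union of sets of lower class. One of them, say $S'\in\bPi{\eta}$ with $1\le\eta<\xi$, has a nonmeagre preimage in $[p']$. By Fact~\ref{f:dst}(1), some extension of $p'$ forces $S'$. Applying (i) and then (ii), we find extensions $q$ of $p$ and $q'$ of $p'$ with $q'\Vdash S'$ and $q'\preceq_\eta q$. By induction $q\Vdash S'$. But also $q\Vdash S$, and $S$ and $S'$ are disjoint. This contradicts Fact~\ref{f:dst}(1).
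\end{pfclaim}

Let $S\supseteq L(b)$ be $\bPi{\alpha}$. Since $p_b\preceq_\alpha p_a$, the Claim and \eqref{eq:forces} give $p_a\Vdash S\cap L(a)$. Hence $S$ meets $L(a)$.
\end{proof}

\subsection{Bounding the strategy}

\begin{proposition}\label{p:basis}
If $\forall$ has a winning strategy in $\cG_\alpha$, then the conclusion of Theorem~\ref{t:bounded} holds.
\end{proposition}

\begin{proof}
Let $\tau$ be such a strategy. Consider the graph whose vertices are the pairs $(h,i)$, where $h$ is a $\tau$-guided history and $i$ is a place of $w_h$. There is an edge from $(h,i)$ to $(h',i')$ if $h'$ extends $h$ by one round and $i'$ is a child of $i$. We label this edge by the corresponding score.

Let $m$ be an even priority. Consider the relation ``is reachable, by a nonempty path with largest label $m$, from''. It is well-founded, since infinitely many such paths in succession would give a $\tau$-guided match with a good thread. Let $\rk_m(h,i)$ be the rank of $(h,i)$ in this relation. Then
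\begin{equation}\label{eq:rank}
\begin{minipage}{0.8\textwidth}
$\rk_m$ does not increase along an edge with label at most $m$, and it decreases along an edge with label $m$.
\end{minipage}
\end{equation}
Let $\widetilde w_h$ be $w_h$ with the tuple of ranks $(\rk_m(h,i))_m$ added to the label of each place $i$. Order these labels by equality of tokens and componentwise comparison of ranks. This is a wqo. By Proposition~\ref{p:wqo}, there is a finite set $H$ of $\tau$-guided histories such that, for every $\tau$-guided history $h'$, some $\widetilde w_h$ with $h\in H$ has a pointed embedding into $\widetilde w_{h'}$. We include the empty history in $H$.

In the lossy game, $\forall$ now starts each round $n$ from a chain $w_{h_n}$ with $h_n\in H$, where $h_0$ is empty. He plays the first three steps as $\tau$ would after $h_n$, which produces a history $h'_n$. In the fourth step he chooses $h_{n+1}\in H$ with a pointed embedding $e_n$ of $\widetilde w_{h_{n+1}}$ into $\widetilde w_{h'_n}$.

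Let $(i_n)$ be a thread of a resulting infinite match. As $e_n$ is pointed, its score in round $n$ is the label of the edge from $(h_n,i_n)$ to $(h'_n,e_n(i_{n+1}))$. Moreover,
\[
\rk_m(h_{n+1},i_{n+1})\le\rk_m(h'_n,e_n(i_{n+1})).
\]
Suppose that the largest score occurring infinitely often is an even number $m$. By \eqref{eq:rank}, the ordinals $\rk_m(h_n,i_n)$ eventually never increase, and they decrease infinitely often. This is impossible, so the strategy is winning.

Since $H$ is finite, the chains $w_h$ with $h\in H$ have at most $N$ places for some $N$. These chains and the switches chosen on them use finitely many nonzero ordinals, of which the largest is $\alpha$. Rename them $1,\dots,k$ in increasing order; then $k\le\alpha$. The renaming affects neither switches nor embeddings.
\end{proof}

\section{From bounded strategies to separators}\label{sec:sep}

We now turn the strategy of Theorem~\ref{t:bounded} into a separator. As we need this for three kinds of structures, we work with arbitrary objects that can be split into a letter and two further objects.

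\subsection{Splitting systems}

\begin{definition}
A \emph{splitting system} is a set $X$ in which each $x\in X$ has a nonempty set of \emph{splittings} $(c,x_0,x_1)\in\Sigma\times X\times X$.

Let $I$ be a table. A family $(Y_i)_{i\in I}$ of subsets of $X$ is \emph{stable} if for every $x\in Y_i$ and every splitting $(c,x_0,x_1)$ of $x$, there is a transition $(i,c,i_0,i_1)$ with $x_0\in Y_{i_0}$ and $x_1\in Y_{i_1}$. Unions of stable families are stable. Hence every family $(Z_i)_{i\in I}$ contains, componentwise, a largest stable family, which we call its \emph{core}.
\end{definition}

\begin{definition}\label{d:levels}
Given $N\ge1$, we define finite Boolean algebras $\cB_1\subseteq\cB_2\subseteq\cdots$ of subsets of $X$. Put $\cB_1=\{\emptyset,X\}$. A set has \emph{level $\xi$} if it is a component of the core of a family of members of $\cB_\xi$ indexed by $\Tok^n$, for some $1\le n\le N$. The algebra $\cB_{\xi+1}$ is generated by $\cB_\xi$ and the finitely many sets of level $\xi$.
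\end{definition}

\begin{definition}
A \emph{run system} for $\bbA$ over $X$ is a set $\cR$ with the following data. Each $r\in\cR$ has an object $x_r\in X$, a state $q_r\in A$, and a \emph{preferred} splitting of $x_r$. For every splitting $\sigma=(c,x_0,x_1)$ of $x_r$ there are given elements $r\sigma0,r\sigma1\in\cR$, with objects $x_0,x_1$, such that $(q_r,c,q_{r\sigma0},q_{r\sigma1})\in\Delta$.

A \emph{path} is a sequence of steps $r_{n+1}=r_n\sigma_nd_n$. We require that $(\Omega(q_{r_n}))_n$ be accepting for every infinite path in which $\sigma_n$ is the preferred splitting of $r_n$ infinitely often. For $q\in A$ we put $X_q=\{x_r\mid q_r=q\}$.
\end{definition}

\begin{theorem}\label{t:key}
Suppose that a $\bPi{\alpha}$ set separates $L(b)$ from $L(a)$, and let $k$ and $N$ be as in Theorem~\ref{t:bounded}. Then, for every run system for $\bbA$ over a splitting system $X$, some finite union of sets of level $k$ separates $X_b$ from $X_a$.
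\end{theorem}

The rest of this section proves the theorem. We attach a subset of $X$ to each chain, and show that $\exists$ can keep this subset nonempty.

\subsection{The meaning of a chain}

Let $\sat_\xi Y$ be the least member of $\cB_\xi$ that contains $Y$. It shrinks as $\xi$ grows, and
\begin{equation}\label{eq:sat}
\sat_\xi\,\sat_\eta Y=\sat_{\min(\xi,\eta)}Y,\qquad
\sat_\xi(U\cap Y)=U\cap\sat_\xi Y\quad\text{for }U\in\cB_\xi.
\end{equation}

An \emph{anchored token} is a triple $(r,q,m)$, consisting of an \emph{anchor} $r\in\cR$ and a token $(q,m)$. An \emph{anchored chain} is a chain of anchored tokens with gaps in $\{1,\dots,k\}$. The anchored chains of a given shape form a table: all tokens take a transition on the same letter, and the anchors do not change. This table is a disjoint union of copies of $\Tok^n$, where $n$ is the number of places. Cores are computed separately in each copy.

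\begin{definition}
For an anchored token $\lambda=(r,q,m)$, let $\ext\lambda$ be the set of all $x_{r'}$ such that $q_{r'}=q$ and there is a path $r=r_0,\dots,r_n=r'$ with $\max_{i<n}\Omega(q_{r_i})=m$. For $n=0$ this maximum is $-1$. We extend the definition to anchored chains by induction:
\begin{itemize}
\item $(\ext{u\,\xi})_u$ is the core of $(\sat_\xi\ext u)_u$, where $u$ ranges over the anchored chains of one shape;
\item $\ext{u\,\xi\,\lambda}=\ext{u\,\xi}\cap\ext\lambda$.
\end{itemize}
\end{definition}

The family $(\ext\lambda)_\lambda$ is stable, since a path can be extended along any splitting. If $(Y_u)_u$ and $(Y'_v)_v$ are stable, then so is $(Y_u\cap Y'_v)_{u,v}$. It follows that $(\ext u)_u$ is stable, and therefore
\begin{equation}\label{eq:sandwich}
\ext u\subseteq\ext{u\,\xi}\subseteq\sat_\xi\ext u.
\end{equation}
If $u$ has at most $N$ places, then $\ext{u\,\xi}$ has level $\xi$, and so belongs to $\cB_{\xi+1}$. Finally, repeated use of \eqref{eq:sat} and \eqref{eq:sandwich} gives
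\begin{equation}\label{eq:trans}
\ext{w[0,j]}\subseteq\sat_{\gap_w(i,j)}\ext{w[0,i]}\qquad\text{for }i<j.
\end{equation}

\begin{lemma}\label{l:loss}
If there is a pointed embedding of $v$ into $w$ that preserves anchored tokens, then $\ext w\subseteq\ext v$.
\end{lemma}

\begin{proof}
Fix the two shapes and the embedding $e$, so that $w$ determines $v$. We show by induction on $i$ that $\ext{w[0,e(i)]}\subseteq\ext{v[0,i]}$ for all $w$ of the given shape. The case $i=0$ is clear.

Let $\xi=\gap_v(i,i+1)$. By \eqref{eq:trans} and the induction hypothesis,
\[
\ext{w[0,e(i+1)]}\subseteq\sat_\xi\ext{v[0,i]}.
\]
For each $u$, let $Y_u$ be the union of the left-hand sides over all $w$ with $v[0,i]=u$. The family $(Y_u)_u$ is stable, because a transition of a chain restricts to a transition on any subset of its places. Hence $Y_u\subseteq\ext{u\,\xi}$. Since $w[0,e(i+1)]$ and $v[0,i+1]$ have the same last label, the induction step follows.
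\end{proof}

\begin{lemma}\label{l:switch}
Let $w$ be an anchored chain with at most $N$ places, and let $(\eta,j)$ be a switch on it with $\eta\le k$. If $\ext w\ne\emptyset$, then $\ext{w^+}\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $v=w[l,j]$ be the copied factor. By \eqref{eq:trans} and Lemma~\ref{l:loss}, we have $\ext w\subseteq\sat_{\eta+1}\ext v$. So $\ext v\ne\emptyset$, which settles the case $\eta=0$.

Let $\eta>0$. Since $\ext w\subseteq\ext{w\,\eta}\in\cB_{\eta+1}$, we obtain from \eqref{eq:sat} that
\[
\emptyset\ne\ext w\subseteq\sat_{\eta+1}\big(\ext{w\,\eta}\cap\ext v\big).
\]
It therefore suffices to prove that
\[
\ext{w\,\eta}\cap\ext u\subseteq\ext{w\,\eta\,u}
\]
for all $w$ with at most $N$ places and all $u$ whose gaps exceed $\eta$. If $u$ has one place, this holds by definition. Assume it for the shape of $u$, and let $\xi>\eta$. As $w$ and $u$ range over their shapes, the sets $\ext{w\,\eta}\cap\ext{u\,\xi}$ form a stable family. Moreover $\ext{w\,\eta}\in\cB_\xi$, so
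\[
\ext{w\,\eta}\cap\ext{u\,\xi}\subseteq\ext{w\,\eta}\cap\sat_\xi\ext u
=\sat_\xi\big(\ext{w\,\eta}\cap\ext u\big)\subseteq\sat_\xi\ext{w\,\eta\,u}.
\]
Hence $\ext{w\,\eta}\cap\ext{u\,\xi}\subseteq\ext{w\,\eta\,u\,\xi}$. Intersecting with $\ext\lambda$ gives the inclusion for $u\,\xi\,\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:key}}

\begin{proof}
Put
\[
S=\bigcup\big\{\ext{(r,b,-1)\,k}\ \big|\ q_r=b\big\}.
\]
All sets in this union have level $k$, so there are finitely many of them. By \eqref{eq:sandwich}, $X_b\subseteq S$. Suppose that $S$ meets $X_a$. Then the initial chain $(b,-1)\,k\,(a,-1)$ can be given anchors so that its meaning is nonempty. We let $\exists$ maintain this property against the strategy of Theorem~\ref{t:bounded}.

Let a round start from $w$ with $\ext w\ne\emptyset$. After the switch, each child inherits the anchor of its parent. By Lemma~\ref{l:switch} there is some $x\in\ext{w^+}$. Write $w^+=u\,\xi\,\lambda$ with $\lambda=(r,q,m)$; if $w^+$ has one place, omit $u\,\xi$ throughout. Choose $r'$ and a path from $r$ to $r'$ witnessing $x\in\ext\lambda$. Let $\sigma=(c,x_0,x_1)$ be the preferred splitting of $r'$.

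Player $\exists$ plays the letter $c$. As $x\in\ext{u\,\xi}$, stability provides a transition $(u,c,u_0,u_1)$ with $x_d\in\ext{u_d\,\xi}$ for both $d$, and she plays this on $u$. At the last place she uses $(q,c,q_{r'\sigma0},q_{r'\sigma1})$. When $\forall$ has picked $d$, she changes the last anchor to $r'\sigma d$. The last label is now $(r'\sigma d,q_{r'\sigma d},-1)$, so $x_d$ lies in the meaning of the new chain. In the fourth step she transfers the anchors along the embedding. The meaning stays nonempty by Lemma~\ref{l:loss}.

Thus the match is infinite. By Proposition~\ref{p:exists} it has a dominant thread. The anchor of this thread is updated exactly in the rounds in which the thread moves to the last place. In such a round, the old and new anchors are joined by a path whose final step uses a preferred splitting. The largest priority on this path, not counting its endpoint, is $\max(m,\Omega(q))$, the score of the thread. The concatenation of these paths is accepting by the definition of a run system. So the thread is good, although the strategy of $\forall$ is winning. This contradiction shows that $S\cap X_a=\emptyset$.
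\end{proof}

\section{Topological characterization of WMSO}\label{sec:char}

In each of our three theorems, the implication from right to left follows from Section~\ref{sec:prel}. For the converse we choose a splitting system and a run system, and check that the sets of Definition~\ref{d:levels} are definable in the required formalism.

\subsection{Binary trees}

\begin{proof}[Proof of Theorem~\ref{t:binary}]
Take an automaton with $K=L(b)$ and $K'=L(a)$. Let $X=T_\Sigma$, where the only splitting of a tree consists of its root label and its two immediate subtrees. The pairs of a tree and an accepting run on it form a run system with $X_q=L(q)$.

We show by induction that all members of $\cB_\xi$, and all sets of level $\xi$, are recognized by weak automata of index $(0,\xi)$. This is clear for $\cB_1$. Suppose that it holds for $\cB_\xi$, and let $(Z_i)_i$ be a family in $\cB_\xi$. To recognize its core, use a state of priority $0$ for each $i$. In this state $\forall$ either starts the automaton for $Z_i$, or asks $\exists$ for a transition from $i$ on the current letter and then picks a direction. So the sets of level $\xi$ have index $(0,\xi)$, and their complements have index $(1,\xi+1)$. Finite unions and intersections need only new states of priority $0$. Hence the members of $\cB_{\xi+1}$ have index $(0,\xi+1)$.

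If a $\bPi{\alpha}$ set separates $K$ from $K'$, then Theorem~\ref{t:key} gives a separator of weak index $(0,k)$ for some finite $k\le\alpha$. Both parts follow, using Fact~\ref{f:binary}.
\end{proof}

\subsection{Trees of arbitrary branching degree}\label{ssec:trees}

From now on $\Sigma=C\times\{0,1\}$. We first let a branching automaton read the children of a node one at a time.

\begin{definition}
Let $\bbB=(B,\delta,\Omega)$ be a branching automaton. The binary automaton $\bbB^\flat$ has as states the elements of $B$, a state $\top$, and the pairs $(M',Q)$ such that $M'\subseteq M$ for some pair $(M,Q)$ occurring in $\delta$. Its transitions are as follows.
\begin{itemize}
\item On $(c,1)$, the state $(M,Q)$ has successors $p$ and $(M-p,Q)$ for any $p\in M$, and successors $p$ and $(M,Q)$ for any $p\in Q$.
\item On $(c,0)$, the state $(\emptyset,Q)$ has successors $\top,\top$. So does $\top$, on every letter.
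\item On a letter of colour $c$, a state $p\in B$ has the transitions of all pairs in $\delta(p,c)$.
\end{itemize}
A state $p\in B$ has priority $\Omega(p)+2$. A pair with $M\ne\emptyset$ has priority $1$. All other states have priority $0$.
\end{definition}

\begin{lemma}\label{l:flat}
If $p\in B$ and $t\in L(p)$ in $\bbB^\flat$, then $\bbB$ accepts $D(t)$ from $p$.
\end{lemma}

\begin{proof}
Take an accepting run on $t$, and give each node $s$ of $D(t)$ the state at $\bar s$, which lies in $B$. The transition at $\bar s$ comes from a pair $(M,Q)$ allowed at $s$. Along $\bar s,\bar s1,\bar s11,\dots$ the multiset $M$ is used up: this is required at a flag $0$, and priority $1$ cannot persist forever. Name the children at which it shrinks. Along an infinite branch of $D(t)$ the parity condition holds, because the states in $B$ carry the highest priorities of $\bbB^\flat$.
\end{proof}

Let $X$ be the set of all trees whose nodes lie in a fixed infinite set. Let $x\in X$ have root colour $c$. If the root is a leaf, the only splitting of $x$ is $((c,0),x,x)$. Otherwise its splittings are $((c,1),x.u,x-u)$, where $u$ is a child of the root and $x-u$ is $x$ with $x.u$ removed.

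We define a run system for $\bbB^\flat$. It contains an element $(x,\top)$ for each $x\in X$, with object $x$, state $\top$, and successors of the same form. Its other elements are the tuples $(y,\rho,s,F)$, where $\rho$ is an accepting run of $\bbB$ on $y\in X$, $s$ is a node of $y$, and $F$ is a finite set of children of $s$.
\begin{itemize}
\item The object is $y.s$ with the subtrees at $F$ removed.
\item The state is $\rho(s)$ if $F=\emptyset$. Otherwise it is $(M',Q_s)$, where $M'$ is the multiset of states of the named children outside $F$.
\item Splitting along a child $u$ leads to $(y,\rho,u,\emptyset)$ and $(y,\rho,s,F\cup\{u\})$. Splitting a leaf $x$ leads to $(x,\top)$ twice.
\item The preferred splitting is along a named child outside $F$, if there is one.
\end{itemize}
Any remaining preferences are arbitrary. Consider an infinite path with infinitely many preferred steps. If it reaches $\top$, it is accepting. If not, and it takes direction $0$ infinitely often, it follows a branch of $\rho$ and is again accepting. Otherwise it eventually stays at one node $s$ and removes all its named children, so its priority is eventually $0$. Thus we have a run system, and $X_p$ contains every tree in $X$ that $\bbB$ accepts from $p$.

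It remains to define cores in $\WMSO$. Call $Z\subseteq X$ \emph{simple} if there are a finite partition of $X$ into $\WMSO$-definable classes and a number $\theta\ge1$ with the following property. Whether $x\in Z$ depends only on the root colour and, for each class, on whether the number of children $u$ of the root with $x.u$ in that class is $0,1,\dots,\theta-1$, finite and at least $\theta$, or infinite. The simple sets form a Boolean algebra. They are $\WMSO$-definable, since $\WMSO$ expresses infinity and can be relativized to subtrees.

Call a table \emph{right-ordered} if the graph with an edge $i\to i_1$ for each transition $(i,c,i_0,i_1)$ has no cycles other than loops. The table of $\bbB^\flat$ is right-ordered. So are its table of tokens and all powers of that table.

\begin{lemma}\label{l:simple}
Let $(Z_i)_{i\in I}$ be a family of simple sets indexed by a finite right-ordered table. Then all components of its core are simple.
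\end{lemma}

\begin{proof}
The complements $V_i$ of these components form the least family closed under two rules:
\begin{enumerate}[(R1)]
\item if $x\notin Z_i$, then $x\in V_i$;
\item if $x$ has a splitting $(c,x_0,x_1)$ such that $x_0\in V_{i_0}$ or $x_1\in V_{i_1}$ for every transition $(i,c,i_0,i_1)$, then $x\in V_i$.
\end{enumerate}
For a family $G=(G_i)_i$, let $\Phi(G)$ be the least family closed under the same rules, except that splittings which remove a child use the premise $x_0\in G_{i_0}$ in place of $x_0\in V_{i_0}$. By the identity $\mu V.f(V,V)=\mu G.\mu V.f(G,V)$, the family $V$ is the least fixpoint of $\Phi$.

Fix a partition that serves for all $Z_i$. The \emph{kind} of a child $u$ of the root of $x$ consists of the class of $x.u$ and the set $J=\{j\mid x.u\in G_j\}$. Let $\mathbf n$ be the vector, with entries in $\mathbb N\cup\{\infty\}$, that counts the children of each kind. We identify a kind $e$ with its unit vector, and put $\infty-1=\infty$.

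Fix the root colour $c$. Then $x\in\Phi(G)_i$ iff $\mathbf n\in E_i$, where the sets $E_i$ do not depend on $G$. Namely, they are the least sets such that $\mathbf n\in E_i$ in each of these cases:
\begin{itemize}
\item $\mathbf n$ violates the counting condition that defines $Z_i$;
\item $\mathbf n=0$, and the one-node trees of colour $c$ lie in $V_i$;
\item there is a kind $e$, with second component $J$, such that $\mathbf n(e)>0$ and every transition $(i,(c,1),i_0,i_1)$ satisfies $i_0\in J$ or $\mathbf n-e\in E_{i_1}$.
\end{itemize}
Say that a set of vectors has \emph{threshold} $\theta$ if it contains both or neither of $\mathbf n$ and $\mathbf n+e$ whenever $\theta\le\mathbf n(e)<\infty$.

\begin{claim}
Each $E_i$ has a threshold.
\end{claim}

\begin{pfclaim}
We use induction along the right-ordering. Let $\theta\ge1$ be a threshold for the condition defining $Z_i$, and for all $E_j$ with $i\to j$ and $j\ne i$. Let $H_e$ be the set of vectors that satisfy the third case for $e$ when the transitions with $i_1=i$ are disregarded. Let $E$ consist of the vectors in the first two cases, together with those $H_e$ for which every transition on $(c,1)$ from $i$ with $i_1=i$ has $i_0\in J$. The sets $H_e$ and $E$ have threshold $\theta+1$.

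Now $\mathbf n\in E_i$ iff one can get from $\mathbf n$ into $E$ by finitely many steps $\mathbf m\mapsto\mathbf m-e$ with $\mathbf m\in H_e$. Suppose that $\theta+1\le\mathbf n(e)<\infty$. A sequence of steps for $\mathbf n$ becomes one for $\mathbf n+e$ if we repeat its first $e$-step. A sequence for $\mathbf n+e$ becomes one for $\mathbf n$ if we omit its first $e$-step. If there is no $e$-step, no change is needed. So $E_i$ has threshold $\theta+1$.
\end{pfclaim}

Within a given tree $x$, read $G$ as a tuple of sets of nodes, identifying $s$ with $x.s$. By the Claim, $s\in\Phi(G)_i$ is expressed by a $\WMSO$-formula with parameters $G$. The rules have finitely many premises, so each membership in the least fixpoint has a finite derivation. Consequently $x\in V_i$ iff there is a finite set $W$ of nodes such that
\begin{quote}
the root belongs to $G_i$ for every tuple $G$ of subsets of $W$ that satisfies $\Phi(G)_j\cap W\subseteq G_j$ for all $j$.
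\end{quote}
For one direction let $W$ contain the nodes of a derivation. For the other, let $G$ be the restriction of the least fixpoint to $W$. So each $V_i$ is $\WMSO$-definable. The equation $V=\Phi(V)$ and the Claim now show that it is simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:trees}]
By Fact~\ref{f:wal}, there is a branching automaton $\bbB$ with states $b$ and $a$ for $\varphi$ and $\psi$. Let $S\subseteq\cT$ be a Borel separator. By Lemma~\ref{l:flat}, the Borel set $D^{-1}(S)$ separates $L(b)$ from $L(a)$ in $\bbB^\flat$. By Lemma~\ref{l:simple}, all members of all $\cB_\xi$ are simple. So Theorem~\ref{t:key} gives a $\WMSO$-sentence that separates $\varphi$ from $\psi$ on $X$. The set of nodes used to define $X$ may have any infinite cardinality. As there are only countably many sentences, one of them works for arbitrarily large cardinalities, and hence on all trees.
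\end{proof}

\subsection{The continuous $\mu$-calculus}

For the modal theorem we need automata only up to $\omega$-unravelling. The $\WMSO$ case of the next lemma adapts the argument of~\cite{JW}.

\begin{lemma}\label{l:omega}
Let $\varphi$ be a bisimulation-invariant sentence of $\MSO$ or $\WMSO$. There is a branching automaton with a state $b$ such that
\begin{enumerate}[(1)]
\item every countable tree accepted from $b$ satisfies $\varphi$;
\item if a countable tree $x$ satisfies $\varphi$, then $x^\omega$ is accepted from $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\MSO$ use Fact~\ref{f:wal}. Let $\varphi\in\WMSO$. The tree $D(t)$ is $\MSO$-interpretable in $t$, and finiteness is $\MSO$-definable on binary trees. So $\{t\mid D(t)\models\varphi\}=L(q_I)$ for a state $q_I$ of some binary automaton $(A,\Delta,\Omega)$.

Our states are the pairs $(q,m)\in A\times\Omega[A]$, with priority $m$, and $b=(q_I,\Omega(q_I))$. Put $(\emptyset,\emptyset)$ into $\delta((q,m),c)$ if $L(q)$ contains a tree with root label $(c,0)$. Next consider any infinite sequence of transitions $(q_n,(c_n,1),q'_n,q_{n+1})$ such that $q_0=q$, $c_0=c$ and $(\Omega(q_n))_n$ is accepting. Let $p_n=(q'_n,\max_{i\le n}\Omega(q_i))$. Put $(M,Q)$ into $\delta((q,m),c)$, where $M$ contains each value of $(p_n)_n$ once, and $Q$ is the set of values taken infinitely often.

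For (1), take an accepting run $\rho$ on a countable tree $x$. At a node that is not a leaf, the pair $(M,Q)$ comes from a sequence as above. Each state in $M$ occurs at some child, and each state in $M\setminus Q$ at exactly one. So we can list all children, with repetitions, as $u_0,u_1,\dots$ with $\rho(u_n)=p_n$. Lay out the sequence of transitions along a rightmost branch, and recursively attach the code of $u_n$ as its $n$-th left subtree. At a leaf, use a tree and run witnessing $(\emptyset,\emptyset)$. This gives a run from $q_I$ on a tree $t$ with $D(t)\bis x$. It is accepting: on a branch that enters infinitely many codes, the maxima of the priorities between left turns are the priorities along a branch of $\rho$, and all other branches are accepting by construction. Hence $x\models\varphi$.

For (2), take $t\in L(q_I)$ with $D(t)\cong x^\omega$, and an accepting run on $t$. At each node of $D(t)$ that is not a leaf, the run supplies a sequence as above. Give the $n$-th child the state $p_n$. For each state in $M\setminus Q$, delete all but one of the children carrying it. Then name one child for each state in $M$. This is an accepting run on the remaining tree. As each node has lost only finitely many children, that tree is still isomorphic to $x^\omega$.
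\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:modal}]
Let $\bbB$ have states $b$ and $a$ as in Lemma~\ref{l:omega} for $\varphi$ and $\psi$. If $S$ is a Borel separator, then $D^{-1}(S)$ separates $L(b)$ from $L(a)$ in $\bbB^\flat$, by Lemmas~\ref{l:flat} and~\ref{l:omega}(1).

Let $X$ be the set of trees whose nodes lie in a fixed countably infinite set. Leaves split as before, but children are no longer removed: the splittings of any other tree $x$ are $((c,1),x.u,x)$, where $c$ is the root colour and $u$ is a child of the root.

We adapt the run system of Section~\ref{ssec:trees}. In a tuple $(y,\rho,s,F)$, now $\rho$ is an accepting run on $y^\omega$, $s$ is a node of $y^\omega$, and $F$ is a finite set of children of $s$. The object is $y.\pi(s)$, and the state is defined as before. To split along a child $u$ of $\pi(s)$, choose a child $u'\notin F$ of $s$ with $\pi(u')=u$, and choose a named one if possible. Such a child exists because $u$ has infinitely many copies. The successors are $(y,\rho,u',\emptyset)$ and $(y,\rho,s,F\cup\{u'\})$. The preferred splitting is along the projection of a named child outside $F$, if there is one. The condition on paths is verified as before. By Lemma~\ref{l:omega}(2), $X_b$ and $X_a$ contain all models in $X$ of $\varphi$ and $\psi$, respectively.

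\begin{claim}
Every member of every $\cB_\xi$ is definable in $\mucML$ over $X$.
\end{claim}

\begin{pfclaim}
The logic $\mucML$ is closed under Boolean operations, so we need only consider cores. Let $I$ be a finite table, let $\zeta_i\in\mucML$ define $Z_i$, and let $\gamma_c$ be the conjunction of literals describing the colour $c$. For $J\subseteq I$, let $I(i,c,J)$ be the set of all $i_0$ for which there is a transition $(i,(c,1),i_0,i_1)$ with $i_1\in J$. On the subtrees of any tree in $X$, the core of $(Z_i)_i$ is the greatest solution of
\[
y_i=\zeta_i\wedge\bigvee_{c\in C}\Big(\gamma_c\wedge\big((\Box\bot\wedge\beta_{i,c})\vee(\Diamond\top\wedge\beta'_{i,c})\big)\Big)\qquad(i\in I),
\]
where
\[
\beta_{i,c}=\bigvee_{(i,(c,0),i_0,i_1)}(y_{i_0}\wedge y_{i_1}),
\qquad
\beta'_{i,c}=\bigvee_{J\subseteq I}\Big(\bigwedge_{j\in J}y_j\wedge\Box\bigvee_{i_0\in I(i,c,J)}y_{i_0}\Big),
\]
and the disjunction in $\beta_{i,c}$ ranges over transitions. The complements form the least solution of the dual system. Its right-hand sides are built from the variables and from $\mucML$-formulas not containing them, using only $\wedge$, $\vee$ and $\Diamond$. Solve this system by eliminating one variable at a time. Each step applies $\mu$ to a continuous formula and substitutes the result for a variable, and both operations preserve the continuous fragment. So the solution is definable in $\mucML$.
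\end{pfclaim}

By Theorem~\ref{t:key}, there is now a formula $\chi\in\mucML$ such that neither $\varphi\wedge\neg\chi$ nor $\psi\wedge\chi$ has a countable tree model. Suppose that one of them has a model at all. Both are bisimulation-invariant, and by Fact~\ref{f:easy} each is expressible in $\MSO$ or in $\WMSO$. In the $\WMSO$ case, take a countable model and unravel it. In the $\MSO$ case, unravel the model, take an accepting run of the automaton from Fact~\ref{f:wal}, and delete the subtrees at all unnamed children. Either way we obtain a countable tree model, a contradiction. Hence $\varphi\models\chi$ and $\psi\models\neg\chi$ over all LTSs.
\end{proof}

\section{Conclusions}

\paragraph{Overview.}
Arbitrary Borel sets are no better than weak formulas at separating $\MSO$-definable properties of trees. As a result, $\mucML$ is the Borel fragment of $\muML$, and the Borel $\MSO$-definable classes of trees are exactly those that are also $\WMSO$-definable. On regular languages of binary trees, the Borel hierarchy and the weak index hierarchy agree level by level. All three results come from one bound on the strategies of $\forall$, namely Theorem~\ref{t:bounded}.

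\paragraph{Future work.}
We leave open whether one can decide if a regular language is Borel; see~\cite{NPS} for recent work related to this problem. By Theorem~\ref{t:binary} it is the same problem as deciding weak definability. Its positive instances are therefore recursively enumerable, as are those of membership in each $\bPi{k}$: enumerate the weak automata and test them for equivalence. A decision procedure would follow from computable bounds on $k$ and $N$ in terms of $\bbA$. The finite basis in Proposition~\ref{p:basis} comes with no such bounds.

A second question concerns uncountable formulas. Equation~\eqref{eq:new} covers the $\mu$-calculus formulas that have an equivalent in $L_{\omega_1\omega}$. We do not know whether an equivalent in modal logic with arbitrary infinite conjunctions is already enough.

\end{document}
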